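\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[hmargin=2.6cm,vmargin=3.4cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\tb}{\textbf}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Packing stability for symplectic manifolds of large dimension}
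\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in all sufficiently large dimensions, every connected symplectic manifold of finite volume is fully filled by $k$ equal balls once $k$ is large. No assumption is made on the class of the symplectic form or on the boundary. This confirms, in these dimensions, a conjecture of F.\ Schlenk which is known to fail in dimension four.
\end{abstract}

\section{Background and main result}

Let $B^{2n}(a)=\{z\in\C^n\,|\,\pi|z|^2<a\}$ be the ball of capacity $a$. For a symplectic manifold $(M,\omega)$ of dimension $2n$ put $\Vol(M)=\int_M\omega^n/n!$, so that $B^{2n}(a)$ has volume $a^n/n!$. The Gromov width $c_G(M)$ is the supremum of the capacities of balls which embed into $M$. When the volume is finite, the $k$-th packing number of $M$ is
$$p_k(M)=\sup\frac{k\Vol B^{2n}(a)}{\Vol(M)}\,,$$
where $a$ ranges over the capacities for which $k$ disjoint copies of $B^{2n}(a)$ embed into $M$. We say that $M$ has \emph{packing stability} if $p_k(M)=1$ for all large $k$. Throughout, embeddings are symplectic, and a manifold with boundary is replaced by its interior.

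McDuff--Polterovich \cite{MP} observed that $p_k(M)$ always tends to $1$. Whether this limit is attained is a much finer question, and the known positive answers are of two kinds:
\begin{itemize}
\item \emph{Closed manifolds}: packing stability holds if $[\omega]$ is rational, by Biran \cite{Biran99} in dimension four and by Buse--Hind \cite{BH} in general. Buse--Hind--Opshtein \cite{BHO} removed the rationality assumption in dimension four, and Entov--Verbitsky \cite{EV} treated K\"ahler tori and hyperk\"ahler manifolds of maximal holonomy.
\item \emph{Manifolds with boundary}: it holds for balls and ellipsoids \cite{BH}, and, by Edtmair \cite{Edtmair}, for all compact connected four-manifolds with smooth boundary. For a ball of dimension at least six, the packing problem by arbitrary balls has recently been solved completely \cite{OpenAI}.
\end{itemize}
The general question was raised by Cieliebak--Hofer--Latschev--Schlenk \cite[Problem 4]{CHLS} and by Schlenk \cite[Conjecture 13.2]{Schlenk18}.
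\begin{conj}\label{conj:main}
Every connected symplectic manifold of finite volume has packing stability.
\end{conj}
\noindent In dimension four this is false. Cristofaro-Gardiner--Hind \cite{CH} found bounded open subsets of $\R^4$ with $p_k<1$ for all $k$, and Edtmair \cite{Edtmair} found a star-shaped counterexample whose boundary is of class $C^{1,\alpha}$ for all $\alpha<1$. In every higher dimension the conjecture has, to our knowledge, remained open, even for closed manifolds. Our result is that it holds as soon as the dimension is large enough.

\begin{thm}\label{thm:main}
There is an integer $n_0$, and for each $n\geq n_0$ a constant $C_n$, with the following property. Let $M$ be a connected symplectic manifold of dimension $2n$. If
$$C_n\delta\leq c_G(M)\quad\text{and}\quad k\,\delta^n/n!<\Vol(M)\,,$$
then $k$ disjoint closed balls of capacity $\delta$ embed into $M$. In particular, if $M$ has finite volume, then
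$$p_k(M)=1\quad\text{for all}\quad k\geq C_n^n\,\frac{n!\Vol(M)}{c_G(M)^n}\,.$$
\end{thm}

\begin{rem}
\begin{itemize}
\item The theorem covers closed manifolds with irrational forms, compact manifolds with boundary, and arbitrary connected open subsets of $\R^{2n}$ of finite volume, however wild their boundary.
\item The threshold is optimal up to the factor $C_n^n$, because $p_k(M)=1$ forces $k\geq n!\Vol(M)/c_G(M)^n$.
\item We have not computed $n_0$. It is determined by one factorization of one diffeomorphism of the plane, whose existence is due to Banyaga. Conjecture \ref{conj:main} remains open for $3\leq n<n_0$.
\end{itemize}
\end{rem}

\noindent\tb{Discussion.} The main idea comes from Zapolsky's proof \cite{Zapolsky} that Liouville manifolds carry no nonzero stable homogeneous quasi-morphisms. There a quasi-morphism yields a monotone invariant functional, a quasi-integral, whose nonlinearity is controlled by the defect, as in Entov--Polterovich--Zapolsky \cite{EPZ}. Driving the defect to zero makes the functional linear, and a linear invariant functional sees nothing but volume. We apply this to a quasi-integral which records obstructions to packings. In \cite{Zapolsky} the defect is made small by the Liouville flow. Here this is done by taking a product of many planes, which is why the dimension has to be large.

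The closest earlier work on packings is \cite{Edtmair}. From it we take the idea of factoring a Hamiltonian diffeomorphism into conjugates of a half-rotation, and of cutting the subgraph of its Hamiltonian accordingly. The comparison of subgraphs goes back to Lalonde--McDuff \cite{LM}. The new point is that in large dimensions, up to an arbitrarily small loss of volume, the number of factors can be bounded independently of the diffeomorphism. The order we use is a variant of the one of Eliashberg--Polterovich \cite{EP}, and the periodicity in Lemma \ref{lem:properties} is modeled on Chekanov's equivalences of product tori \cite{Chekanov}. That a ball becomes symplectically small when suitable Lagrangian pieces are removed is known from \cite{Biran01,SSVZ}.

\section{Proof}

The argument has a geometric part, which occupies Section \ref{ss:subgraphs}, and an algebraic part, which occupies Section \ref{ss:QIs}. They are combined in Section \ref{ss:proof}.

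\medskip
\noindent\tb{Overview of the proof.} Put $m=n-1$. Up to a small loss of volume, $M$ is filled by a fixed domain together with a very thin and very long spike. Their union is essentially the subgraph $\{\pi|w|^2\leq G(x)\}\subset\R^{2m}\times\C$ of a function $G$. A factorization of the time-one map of $G$ into flows of nonnegative Hamiltonians gives a packing of this subgraph by the subgraphs of the factors. We would therefore like to trade the spike for flows whose subgraphs are balls. The difference between the two is a diffeomorphism with zero Calabi invariant, but it degenerates as the loss of volume tends to zero. We show that every such diffeomorphism is, up to a harmless error, a product of a \emph{bounded} number of commutators. Each commutator is then absorbed by four ellipsoids of fixed size.

To obtain the bound, we map functions to their flows, taken modulo boundedly many commutators. This is a quasi-integral with values in an ordered group, and its nonlinearity is controlled by an element $D\geq0$ of that group, the defect. By running one relation in $\nu$ planes simultaneously we obtain $\nu D\leq CD$, with $C$ independent of $\nu$. Thus $D=0$ for large $\nu$. The quasi-integral is then additive, and by invariance it depends only on the integral of a function. By monotonicity, diffeomorphisms supported near sets of large codimension are bounded above by zero, and the general case reduces to this one.

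\begin{rem}
For $m=1$ there is no such bound, since the quasi-morphisms of \cite{CGHMSS} are Hofer Lipschitz and some of them are unbounded on the kernel of the Calabi homomorphism of any given disk in the sphere. This agrees with the failure of Conjecture \ref{conj:main} in dimension four.
\end{rem}

We use the following conventions. The flow of $H$ is $\phi_H^\theta$, and $\phi_H=\phi_H^1$. For an open set $U\subset\R^{2l}$, $\Ham(U)$ is the group generated by Hamiltonians with compact support in $U$, and $\Cal(\phi_H)=\int_0^1\int H_\theta\,d\Vol\,d\theta$. Banyaga's theorem \cite{Banyaga} says that if $U$ is a ball or all of $\R^{2l}$, then $\ker\Cal\subset\Ham(U)$ is a simple group; in particular it is perfect. If $\tau$ displaces $\supp f\cup\supp g$ from itself, then $\tau f\tau^{-1}$ commutes with $g$, which gives the classical identity
\begin{equation}\label{eq:commutator}
[f,g]=fgf^{-1}g^{-1}=(f\tau f^{-1})\,\tau^{-1}\,(g\tau g^{-1})\,(gf\tau^{-1}f^{-1}g^{-1})\,.
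\end{equation}

\subsection{Subgraphs}\label{ss:subgraphs}

On $\C$ we use the coordinates $p=\pi|w|^2$ and $\theta\in\R/\Z$, with the angle oriented so that the flow of $-p$ increases $\theta$. Let $W=\R^{2l}$. For a Hamiltonian $H$ on $W$ with complete flow, the map
\begin{equation}\label{eq:suspension}
\Phi_H(x,\theta,p)=\big(\phi_H^\theta(x),\ \theta,\ p+H_\theta(\phi_H^\theta(x))\big)
\end{equation}
is a symplectomorphism of $W\times\R\times\R$.

\begin{defin}
Let $V\in C_c^\infty(W)$. A \emph{$V$-homotopy} is a smooth family $(H^\lambda)_{\lambda\in[0,1]}$ of Hamiltonians on $W$, $1$-periodic in $\theta$, such that their flows are complete and preserve $V$, the map $\phi_{H^\lambda}$ does not depend on $\lambda$, and there is a point of $W$ at which all the $H^\lambda_\theta$ and $dH^\lambda_\theta$ vanish.
\end{defin}
\noindent The last condition will always be evident. Our Hamiltonians are either quadratic, or sums of compactly supported functions of separate groups of variables.

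\begin{lemma}\label{lem:graphs}
Let $H^\lambda$ be a $V$-homotopy, and let $c_1\leq c_2$ be such that $c_1+H^\lambda>0$ on $\supp V$ for all $\lambda$. Then there is $\Psi\in\Ham(W\times\C)$ which preserves $V$ and, over $\supp V$, maps $\{p\leq c+H^0\}$ onto $\{p\leq c+H^1\}$ for each $c\in[c_1,c_2]$. On the band $\{x\in\supp V,\ c_1\leq p-H^0\leq c_2\}$ it equals $\Phi_{H^1}\Phi_{H^0}^{-1}$. It is generated in a ball whose size depends only on $\supp V$, on $c_2$, and on a bound for $|H^\lambda|$ over $\supp V$.
\end{lemma}
\begin{proof}
Since the time-one maps agree, the isotopy $\Psi_\lambda=\Phi_{H^\lambda}\Phi_{H^0}^{-1}$ descends to $W\times\R/\Z\times\R$. It preserves $V$ and $\theta$, commutes with translations in $p$, and pulls $p-H^\lambda$ back to $p-H^0$. The closed $1$-form generating it vanishes along the cylinder over the common critical point, so it is exact. Thus $\Psi_\lambda$ is generated by a function $J_\lambda(x,\theta)$ which Poisson commutes with $V$.

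Multiply $J_\lambda$ by a cutoff in $x$ equal to $1$ near $\supp V$, and by a cutoff in $p$ which is compactly supported in $(0,\infty)$ and equals $1$ near the trajectories of the band. The new isotopy extends to $W\times\C$, preserves $V$, and agrees with $\Psi_\lambda$ on the band. Hence it also carries the region below each hypersurface $\{p=c+H^0\}$ to the region below its image.
\end{proof}

Let $\beta\in C_c^\infty((0,1))$ satisfy $0\leq\beta\leq2$ and $\int\beta=1$. The \emph{concatenation} $h_1*\dots*h_L$ of Hamiltonians $h_i$ is the $1$-periodic Hamiltonian which, for $\theta\in[\frac{i-1}L,\frac iL]$, runs through the flow of $h_i$ with speed $L\beta(L\theta-i+1)$. Its time-one map is $\phi_{h_L}\cdots\phi_{h_1}$. If the flows of the $h_i$ preserve $V$, then linear interpolation between two choices of $\beta$ is a $V$-homotopy.

Given $A,\sigma>0$, there is an embedding $(\theta',p')$ of the disk $\{p\leq A\}$ into the half-strip $(0,1)\times(0,\infty)$ with $p'\leq p+\sigma$, see \cite[Section 3.1]{Schlenk05}. The \emph{sector embeddings}
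$$e_i=\big((\theta'+i-1)/L,\ Lp'\big)\colon\{p\leq A\}\to\C\,,\quad i=1,\dots,L\,,$$
have disjoint images. Being embeddings of a closed disk, they extend to elements of $\Ham\big(B^2(L(A+\sigma)+1)\big)$. Choose $\beta$ equal to $1$ on the range of $\theta'$, and let $H=h_1*\dots*h_L$. If $h_i$ is autonomous, then $H=Lh_i$ over the image of $e_i$, and so
\begin{equation}\label{eq:sector}
\tfrac1L(p-H)\circ(\id\times e_i)\leq p-h_i+\sigma\quad\text{on }\{p\leq A\}\,.
\end{equation}

The next lemma supplies the spike. It is a relative version of Schlenk's theorem that long thin polydisks almost fill any connected manifold \cite[Chapter 6]{Schlenk05}. Let $P(r)\subset\R^{2m}$ be the product of $m$ closed disks of area $r$ centered at $0$.

\begin{lemma}\label{lem:spike}
Let $X\subset\R^{2m}\times\C$ be a compact convex body with $\{0\}\times\D\subset X\subset\R^{2m}\times\D$ for some closed round disk $\D$ centered at $0$. Suppose that a neighborhood of $X$ is embedded into a connected manifold $M$ of dimension $2m+2\geq4$, and let $0<v<\Vol(M)-\Vol(X)$. Then for all sufficiently small $r$ the set $X\cup\big(P(r)\times\{p\leq v/r^m\}\big)$ embeds into $M$.
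\end{lemma}
\begin{proof}
\tb{Step 1: a model.} By Vitali's covering theorem, $M\setminus X$ contains finitely many disjoint embedded boxes $Q_j\times\D_j$ of total volume greater than $v$. Here $Q_j\subset\R^{2m}$ is a closed coordinate cube centered at $0$, and $\D_j$ is a closed round disk, of area $A_j$. Place the $\D_j$ far out in $\C$, with centers on distinct rays from $0$, and let $\Gamma_j$ be the segment of the $j$-th ray joining $\D$ to $\D_j$. We claim that a neighborhood of
$$Y=X\cup\bigcup_j\big(\{0\}\times\Gamma_j\big)\cup\bigcup_j\big(Q_j\times\D_j\big)$$
embeds into $M$. The complement of $X$ and the boxes in $M$ is connected, so the given embeddings extend over the segments by disjoint embedded arcs. Their differentials extend along the segments as symplectic bundle maps, because the stabilizer of a nonzero vector in the linear symplectic group is connected. Moser's argument along the arcs, relative to their ends, proves the claim.

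\tb{Step 2: a cyclic permutation.} Fix a small $\eta>0$. Tile $\R^{2m}$ by coordinate cubes of side $\sqrt{(1+\eta)r}$, one of them centered at $0$. Let $\ell_j$ be the number of tiles in $\Int Q_j$, so that $\ell_jr^m\to(1+\eta)^{-m}\Vol(Q_j)$ as $r\to0$. Number these tiles so that consecutive ones share a facet.

Working in each planar factor, we find a Hamiltonian diffeomorphism $g$ which moves $P(r)$ into a closed cube $Q'$ in the interior of the central tile. Every tile contains the corresponding translate of $Q'$. Two tiles with a common facet differ in only one planar factor. Their copies of $Q'$ can therefore be interchanged inside their union: interchange two squares in that plane, and cut off in the other variables. Perform the interchanges $(12)(34)\cdots$ and then $(23)(45)\cdots$. The result permutes the $\ell_j$ copies of $Q'$ cyclically.

All these maps are rescalings of finitely many models which do not depend on $r$, so their Hamiltonians are $O(r)$. After conjugating by $g$ we obtain, for small $r$, a $1$-periodic Hamiltonian $K^j$ supported in $\Int Q_j$ such that $|K^j|\leq\eta$ and the sets $(\phi_{K^j})^i(P(r))$, $0\leq i<\ell_j$, are disjoint. We may assume that $K^j_\theta=0$ for $\theta\in[0,\frac14]$.

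\tb{Step 3: spirals.} Use polar coordinates $(\theta,p)$ on $\D_j$ in which $\Gamma_j$ arrives at $\theta=\frac18$, and let $R_j=(0,\ell_j)\times(2\eta,A_j-2\eta)$. By Step 2, the map \eqref{eq:suspension} for $K^j$, with $\theta$ reduced modulo $1$, embeds $P(r)\times R_j$ into $Q_j\times\D_j$. It is the inclusion for $\theta<\frac14$, and over the sector $0<\theta<\frac14$ its entire image lies in $\{p<A_j-2\eta\}$.

Prolong $\Gamma_j$ radially to $p=A_j-2\eta$, and glue the rectangles $R_j$, along their parts with $\theta<\frac14$, to a thin neighborhood of $\D\cup\bigcup_j\Gamma_j$. This gives an open simply connected surface $\Sigma$ and, for small $r$, an embedding of $P(r)\times\Sigma$ into the neighborhood from Step 1. It is the inclusion near $P(r)\times\D$, and no other points are mapped to $X$. If $\eta$ and then $r$ are small, the area of $\Sigma$ exceeds $v/r^m$. By Moser's theorem the disk $\{p\leq v/r^m\}$ then embeds into $\Sigma$ by a map which is the identity near $\D$. The lemma follows.
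\end{proof}

\subsection{Quasi-integrals}\label{ss:QIs}

The goal of this section is the following result, which is proved at its end.

\begin{prop}\label{prop:commutators}
There is $m_0$ such that for each $m\geq m_0$ there are an integer $N\geq1$ and $R>1$ with the following property. For every $\phi\in\Ham(B^{2m}(1))$ with $\Cal(\phi)=0$ and every $\eps>0$ we can write $\phi=\gamma\,\phi_H$, where $\gamma$ is a product of $N$ commutators in $\Ham(B^{2m}(R))$, and $H$ is a Hamiltonian supported in $B^{2m}(R)$ with $H\leq\eps$.
\end{prop}

To keep track of uniformity we work with families. Fix a set $I$ and numbers $\eps_\iota>0$, $\iota\in I$. A \emph{family} of compactly supported functions is a collection indexed by $I$, with all supports in one ball. A family of diffeomorphisms is a collection in $\Ham(B)$ for one ball $B$. We suppress the index. A quantity is \emph{negligible} if its absolute value is at most $C\eps_\iota$, with $C$ independent of $\iota$.

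\begin{defin}
For families $\phi,\psi$ of diffeomorphisms of $\R^{2m}$, write $\phi\preceq\psi$ if there are a ball $B$ and constants $N,C$ such that for every $\iota$ we have $\psi_\iota^{-1}\phi_\iota=\gamma_\iota\phi_{H_\iota}$, where $\gamma_\iota$ is a product of $N$ commutators in $\Ham(B)$, and $H_\iota\leq C\eps_\iota$ is supported in $B$.
\end{defin}
\noindent The families $\phi\preceq\id$ form a conjugation-invariant semigroup which contains all commutators. Hence, after identifying $\phi$ with $\psi$ whenever $\phi\preceq\psi\preceq\phi$, we obtain a partially ordered abelian group $\cA$, which we write additively.

Let $m=d+\nu+3$, with $d,\nu$ to be chosen, and write
$$\R^{2m}=W\times\C\times\C^2\,,\qquad W=\R^{2d}\times\C^\nu\,.$$
The coordinates are $(x,z_1,\dots,z_\nu)$ on $W$, $w$ or $(\theta,p)$ on $\C$, and $y$ on $\C^2$. Put $b(y)=\pi|y_1|^2-\pi|y_2|^2$. Fix a nonzero smooth function $\chi\geq0$ of $|y_1|,|y_2|$ with compact support in $\{1<b<2\}$. For a family $A$ of functions on $W\times\C$ set
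$$\wh A(\xi,y)=\chi(y)\,A\big(\xi/\sqrt{b(y)}\big)\,,$$
and let $[A]\in\cA$ be the class of $\phi_{\wh A}$. The first three properties below say that $A\mapsto[A]$ is an invariant symplectic quasi-integral with values in $\cA$. The factor $\C^2$ is there to provide the fourth.

\begin{lemma}\label{lem:properties}
There is $p_0>0$, depending only on $\chi$, such that the following hold.
\begin{itemize}
\item \tb{(monotonicity):} If $A-A'$ is bounded above by a negligible quantity, then $[A]\leq[A']$;
\item \tb{(quasi-linearity):} If $\{A,A'\}=0$, then $[A+A']=[A]+[A']$;
\item \tb{(invariance):} $[A\circ\Psi]=[A]$ for every family $\Psi$ of diffeomorphisms of $W\times\C$;
\item \tb{(periodicity):} If $A$ is supported in $\{p\geq p_0\}$ and $A^+(\cdot,\theta,p)=A(\cdot,\theta,p-1)$, then $[A^+]=[A]$.
\end{itemize}
\end{lemma}
\begin{proof}
The path $(\phi_K^\theta)^{-1}\phi_H^\theta$ is generated by $(H-K)\circ\phi_K^\theta$, which gives monotonicity. The functions $\wh A$ depend on $y$ only through the commuting functions $|y_1|,|y_2|$, so $\{A,A'\}=0$ implies $\{\wh A,\wh{A'}\}=0$. This gives quasi-linearity.

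Let $\Psi$ be generated by $J$. Multiply $b(y)J(\xi/\sqrt{b(y)})$ by a cutoff in $|y_1|,|y_2|$ which equals $1$ near $\supp\chi$ and is supported in $\{b>0\}$. The resulting time-one map $\wh\Psi$ preserves $|y_1|,|y_2|$, and over $\supp\chi$ it sends $\xi$ to $\sqrt b\,\Psi(\xi/\sqrt b)$. Therefore $\wh{A\circ\Psi}=\wh A\circ\wh\Psi$, and invariance follows because $\cA$ is abelian.

The flow of $b$ is a loop in $SU(2)$. Contracting it, we get quadratic Hamiltonians $H^\lambda$ on $\C^2$ with $H^0=0$ and $H^1=b$. They form a $V$-homotopy for a radial function $V$ equal to $1$ on $\supp\chi$. Take $p_0$ greater than all $|H^\lambda|$ on $\supp V$. For any $c_2\geq p_0$, Lemma \ref{lem:graphs} gives a Hamiltonian diffeomorphism of $\C\times\C^2$ which on $\{p_0\leq p\leq c_2,\ y\in\supp\chi\}$ is
$$(\theta,p,y)\mapsto\big(\theta,\ p+b(y),\ \phi_b^\theta(y)\big)\,.$$
This preserves $|y_1|,|y_2|$ and increases $p/b$ by $1$. Since $b>1$ on $\supp\chi$, for large $c_2$ this region contains the projection of $\supp\wh A$. After a cutoff in $W$, the diffeomorphism carries $\wh A$ to $\wh{A^+}$.
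\end{proof}

We will also apply invariance to a fixed Hamiltonian isotopy without compact support, since it can be cut off away from the supports of the functions involved. Periodicity will mostly be used in the following form. Suppose that $A$ is a function of $p$ and of pairwise commuting functions on $W$, and that it is supported in $\{p\geq p_0\}$. Then
\begin{equation}\label{eq:periodization}
\sum_{j\in\Z}A(\cdot,p+j)=0\quad\Longrightarrow\quad[A]=0\,.
\end{equation}
Indeed, $A=F-F^+$, where $F=\sum_{j\geq0}A(\cdot,p-j)$ has compact support in $\{p\geq p_0\}$ and commutes with $F^+$.

Fix a smooth function $\varpi\geq0$ supported in $[0,2]$ with $\sum_{j\in\Z}\varpi(s+j)=1$, and put $\rho(s)=\int_s^\infty\varpi$. Thus $\rho$ decreases from $1$ to $0$ on $[0,2]$. Let
$$u(p)=\rho(p-p_0)-\mu\,\varpi(p-p_0)\,,$$
where the constant $\mu$ is chosen so that $\int_0^\infty u=0$.

\begin{defin}
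Let $V\in C_c^\infty(W)$ be a nonnegative function independent of $\iota$. For smooth functions $h=(h_\iota)$ on $W$ and positive numbers $t=(t_\iota)$, put
$$\zeta_V(h)=\big[\,V\,h\,\varpi(p-p_0)\,\big]\,,\qquad D_t(V)=-\big[\,t\,V\,u(p)\,\big]\,.$$
We call $D_t(V)$ the \emph{defect}.
\end{defin}

The name is justified by the next lemma, which plays the role of the quasi-morphism inequality.

\begin{lemma}\label{lem:defect}
Fix $L$. Let $h_1,\dots,h_L,h$ be functions on $W$, indexed by $I$, which commute with $V$. Suppose that $h_1*\dots*h_L$ can be turned into $h$ by a fixed number of moves, each of which is either a $V$-homotopy, or a change from $H$ to $H'$ with $t(H-H')$ negligible. Suppose also that all the Hamiltonians involved are bounded independently of $\iota$. Then
$$\sum_{i=1}^L\zeta_V(th_i)\leq\zeta_V(th)+(L-1)D_t(V)\,.$$
In particular, taking $L=2$ and $h_1=h_2=h=0$, we have $D_t(V)\geq0$.
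\end{lemma}
\begin{proof}
Choose $c$ so that $c-p_0$ exceeds the absolute values of all the Hamiltonians involved. For a periodic Hamiltonian $H$ on $W$ put
$$E_L(H)=t\,V\,\rho\Big(\frac{p-H_\theta}{L}-c\Big)\,.$$

\tb{Step 1: superadditivity.} Take sector embeddings $e_i$ of the disk $\{p\leq2c+2\}$, which contains the projections of the supports of all the $E_1(h_i)$, with $\sigma=\min(1,\eps/t)$. Let $H=h_1*\dots*h_L$, with the corresponding $\beta$. The functions $E_1(h_i)\circ(\id\times e_i)^{-1}$ have disjoint supports, and by \eqref{eq:sector} their sum is at most $tV\rho\big(\frac{p-H}L-c-\sigma\big)$. This differs negligibly from $E_L(H)$. The class $[E_L(H)]$ is unchanged by the moves, and by a change of $\beta$: for $V$-homotopies use Lemma \ref{lem:graphs} with $c_1=Lc$, $c_2=L(c+2)$, and for the other moves use monotonicity. Therefore
\begin{equation}\label{eq:super}
\sum_{i=1}^L[E_1(h_i)]\leq[E_L(h)]\,.
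\end{equation}

\tb{Step 2: autonomous Hamiltonians.} We have
$$E_L(h)-E_L(0)=tV\int_0^h\frac1L\,\varpi\Big(\frac{p-s}L-c\Big)\,ds\,,$$
and the integer translates in $p$ of the integrand add up to $1$. Hence \eqref{eq:periodization} applies to $E_L(h)-E_L(0)-tVh\,\varpi(p-p_0)$. The same holds for $E_1(h_i)$, and we get
$$[E_L(h)]=[E_L(0)]+\zeta_V(th)\,,\qquad[E_1(h_i)]=[E_1(0)]+\zeta_V(th_i)\,.$$

\tb{Step 3: the constant term.} The function
$$\rho(p/L-c)-L\rho(p-c)+(L-1)u(p)$$
vanishes for $p\leq p_0$ and has zero integral. The integer translates of its derivative add up to $-1+L-(L-1)=0$. Thus its own translates add up to a constant, which is its integral, namely zero. By \eqref{eq:periodization},
$$[E_L(0)]-L[E_1(0)]=(L-1)D_t(V)\,.$$
Substituting the last two steps into \eqref{eq:super} gives the lemma.
\end{proof}

We now show that the defect disappears when there are enough planar factors.

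\begin{prop}\label{prop:zero_defect}
There are an integer $\nu$ and a function $\kappa\in C_c^\infty(\C)$ with $\kappa\geq0$ and $\kappa(0)=1$, both independent of $d$ and $I$, such that for every nonnegative $\kappa_0\in C_c^\infty(\R^{2d})$ the function
$$V=\kappa_0(x)\,\kappa(z_1)\cdots\kappa(z_\nu)$$
satisfies $D_t(V)=0$ for all $t$.
\end{prop}
\begin{proof}
\tb{Step 1: a relation in the plane.} The function $U(z)=u(\pi|z|^2)$ on $\C$ is smooth and has zero integral. Products of elements $\phi_f\,\phi_{-f\circ g}$, with $f\in C_c^\infty(\C)$ and $g\in\Ham(\C)$, form a nontrivial normal subgroup of $\ker\Cal$. By Banyaga's theorem it contains $\phi_U$. Hence there is a list of functions $F_1=-U,F_2,\dots,F_L$ with
$$\phi_{F_L}\cdots\phi_{F_1}=\id\,,$$
in which $F_2,\dots,F_L$ split into pairs of the form $f,\,-f\circ g$. The group $\Ham(\C)$ is contractible, by Smale's theorem \cite{Smale} and Moser's argument. So the loop generated by $F_1*\dots*F_L$ contracts through loops generated by compactly supported periodic Hamiltonians $K^\lambda$.

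Choose a radial $\kappa\colon\C\to[0,1]$ whose support is a disk, and which equals $1$ near the origin and near the supports of the $F_i$, the $K^\lambda$, and the isotopies generating the maps $g$. Let $q$ be an integer such that $q-1$ exceeds the area of $\supp\kappa$. None of these choices involves $\nu$, so we may put
$$\nu=q(L-1)+1\,.$$

\tb{Step 2: the relation in all the planes at once.} Let $h_i=\sum_{j=1}^\nu F_i(z_j)$. Then $\sum_jK^\lambda(z_j)$ is a $V$-homotopy from $h_1*\dots*h_L$ to $0$, and Lemma \ref{lem:defect} applies. The terms coming from a pair $f,\,-f\circ g$ cancel, by invariance under $g\times\dots\times g$, which preserves $V$. By quasi-linearity, what remains is
\begin{equation}\label{eq:upper}
\sum_{j=1}^\nu\zeta_V\big(-tU(z_j)\big)\leq(L-1)D_t(V)\,.
\end{equation}

\tb{Step 3: each summand controls the defect.} For a nonnegative $\alpha\in C_c^\infty(\C)$, let $V_j(\alpha)$ be $V$ with the factor $\kappa(z_j)$ replaced by $\alpha(z_j)$. Put $\alpha_i(z)=\varpi(\pi|z|^2-p_0-i)$. The interchange of $z_j$ and $w$ is unitary, hence Hamiltonian. Since $\kappa U=U$, invariance gives
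$$\zeta_V\big(-tU(z_j)\big)=D_t(V_j(\alpha_0))\,.$$
The same interchange shows that periodicity holds in the variable $z_j$ too, so that $D_t(V_j(\alpha_i))$ is independent of $i\geq0$.

The function $\alpha=\alpha_0+\dots+\alpha_{q-1}$ equals $1$ on an annulus of area $q-1$. Move $\kappa$ by an element of $\Ham(\C)$ to a function $\kappa'$ supported in the interior of this annulus. Then $\alpha-\kappa'$ is nonnegative and commutes with $\kappa'$. Since defects are nonnegative,
$$D_t(V)=D_t(V_j(\kappa'))\leq D_t(V_j(\kappa'))+D_t(V_j(\alpha-\kappa'))=D_t(V_j(\alpha))=q\,\zeta_V\big(-tU(z_j)\big)\,.$$
Summing over $j$ and using \eqref{eq:upper}, we find $\nu D_t(V)\leq q(L-1)D_t(V)$. By the choice of $\nu$ this means $D_t(V)\leq0$, and so $D_t(V)=0$.
\end{proof}

From now on $\nu$ and $V$ are as in the proposition, with $\kappa_0=1$ near the closure of the cube $Q=(-1,1)^{2d}$, and we write $\zeta=\zeta_V$. We regard functions on $Q$ as functions on $W$. As in \cite{Zapolsky}, zero defect gives additivity, and invariance then leaves only the volume.

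\begin{coroll}\label{cor:volume}
If $f$ is a family in $C_c^\infty(Q)$ and $\int f$ is negligible, then $\zeta(f)=0$.
\end{coroll}
\begin{proof}
We first show that $\zeta$ is additive on families in $C_c^\infty(Q)$. Given $f_1,f_2$, choose $s=(s_\iota)$ positive and so small that $s|f_i|\leq1$ and $s\|\{f_1,f_2\}\|_{C^0}\leq\eps$. Put $h_i=sf_i$ and $t=1/s$. The flow of $h_1*h_2$ has the form $\phi_{h_2}^{a_2(\theta)}\phi_{h_1}^{a_1(\theta)}$. Interpolating both $a_i$ linearly to $a(\theta)=\int_0^\theta\beta$ is a $V$-homotopy to
$$\beta(\theta)\big(h_2+h_1\circ\phi_{h_2}^{-a(\theta)}\big)\,.$$
This differs from $\beta(\theta)(h_1+h_2)$ by at most $2s^2\|\{f_1,f_2\}\|_{C^0}\leq2\eps/t$, and the latter is $V$-homotopic to $h_1+h_2$. Lemma \ref{lem:defect} gives
$$\zeta(f_1)+\zeta(f_2)\leq\zeta(f_1+f_2)+D_{1/s}(V)=\zeta(f_1+f_2)\,.$$
Since $\zeta(-f)=-\zeta(f)$, the same inequality for $-f_1,-f_2$ gives equality.

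Now let $\int f$ be negligible. Subtracting a negligible multiple of a fixed bump function, we may assume that $\int f=0$. Then $f=\sum_{j=1}^{2d}\partial_jv_j$ with $v_j\in C_c^\infty(Q)$. Let $\tau_j$ be the translation by $\eta$ in the $j$-th coordinate. For sufficiently small $\eta=(\eta_\iota)$, the function $f$ differs negligibly from
$$\sum_{j=1}^{2d}\big((v_j/\eta)\circ\tau_j-v_j/\eta\big)\,,$$
and all the terms are supported in $Q$. The translations can be cut off to Hamiltonian diffeomorphisms supported in $\{\kappa_0=1\}$, which preserve $V$. By additivity and invariance, $\zeta(f)=0$.
\end{proof}

We can now prove the result announced at the beginning of the section.

\begin{proof}[Proof of Proposition \ref{prop:commutators}]
Put $m_0=2\nu+8$. For $m=d+\nu+3\geq m_0$ we have $m+1<2d$. For $f\in C_c^\infty(Q)$, the Hamiltonian on $\R^{2m}$ which represents $\zeta(f)$ has the form $\Omega\cdot(f\circ\mathrm{pr})$, where $\mathrm{pr}=x/\sqrt{b(y)}$ and $\Omega\geq0$ is a fixed function, positive somewhere on $\{x=0\}$. Choose a ball $B_0\subset\R^{2m}$ of diameter less than $1$, on whose closure $\Omega>0$ and $\mathrm{pr}\in Q$. By translating and rescaling, it is enough to prove the proposition with $B_0$ in place of $B^{2m}(1)$, and some ball in place of $B^{2m}(R)$.

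Let $\phi\in\Ham(B_0)$ have zero Calabi invariant, and let $\eps>0$. By Banyaga's theorem $\phi=\prod_{i=1}^l[a_i,b_i]$ with $a_i,b_i\in\Ham(B_0)$. We have no control over $l$. Put $s=\eps/(4lm)$, and let
$$\Lambda=\{\xi\in\C^m\,|\,\operatorname{Re}\xi\in s\Z^m\}\,,$$
which is a union of parallel Lagrangian planes.

\tb{Step 1: splitting off a thin part.} Call a collection $(\psi_\eta)_{\eta>0}$ in $\Ham(B_0)$ \emph{thin} if it is generated by Hamiltonians which are bounded independently of $\eta$, and whose supports, as $\eta\to0$, eventually lie in any neighborhood of a compact set $Z\subset\overline{B_0}$. Here $Z$ is required to be covered by finitely many smooth images of $(m+1)$-dimensional cubes. Products and inverses of thin collections are thin, and so are their conjugates by fixed elements of $\Ham(B_0)$.

Let $a=\phi_F\in\Ham(B_0)$. Choose cutoffs $\chi_\eta$ with values in $[0,1]$, equal to $1$ near $\Lambda$ and supported in its $\eta$-neighborhood. The Hamiltonians $F_\theta\cdot\big(\chi_\eta\circ(\phi_F^\theta)^{-1}\big)$ generate a thin collection $\psi_\eta$, with $Z=\overline{B_0}\cap\bigcup_{\theta\in[0,1]}\phi_F^\theta(\Lambda)$. Near $\Lambda$ we have $\psi_\eta=a$, so $a'=\psi_\eta^{-1}a$ is supported in $B_0\setminus\Lambda$.

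Do this for all the $a_i$ and $b_i$. The word $\prod[a_i',b_i']$ differs from $\phi$ by a product of conjugates of the thin factors and their inverses by words in the original $a_i,b_i$. Hence
$$\phi=\Psi_\eta\prod_{i=1}^l[a_i',b_i']\,,\quad\text{with }(\Psi_\eta)\text{ thin}\,.$$

\tb{Step 2: the remaining commutators are small.} Let $\sigma$ be a smooth $2s$-periodic function with $|\sigma|\leq s$ and $|\sigma'|\leq1$, such that $|\sigma'|=1$ outside a small neighborhood of $s\Z$. The time-one map of $\sum_{i=1}^m\sigma(\operatorname{Re}\xi_i)$ moves every point outside a small neighborhood of $\Lambda$ by a distance between $1$ and $\sqrt m$. Thus any compact subset of $B_0\setminus\Lambda$ is displaced by a Hamiltonian bounded by $ms$, which can be cut off to a ball depending only on $B_0$. By \eqref{eq:commutator}, for every $\eta$ the product $\prod[a_i',b_i']$ is generated in that ball by a Hamiltonian bounded by $4lms=\eps$.

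\tb{Step 3: the thin part.} Let $Z$ be the compact set associated with $(\Psi_\eta)$. Since $m+1<2d$, the compact set $\mathrm{pr}(Z)\subset Q$ has measure zero. So there is a nonnegative $f\in C_c^\infty(Q)$ with $\int f\leq\eps$ which is as large as we wish near $\mathrm{pr}(Z)$. For such an $f$ and for small $\eta$, the Hamiltonian generating $\Psi_\eta$ is everywhere at most $\Omega\cdot(f\circ\mathrm{pr})$.

Finally, let $I$ be the set of all pairs $\iota=(\phi,\eps)$, with $\eps_\iota=\eps$, and make the above choices for each pair. The three steps show that the class in $\cA$ of the tautological family $\phi$ is at most $\zeta(f)$. This is zero by Corollary \ref{cor:volume}, so $\phi\preceq\id$. The ball and the constants $N,C$ in the definition of $\preceq$ serve all pairs at once, and the pair $(\phi,\eps/C)$ gives the required factorization.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}

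Put $n_0=m_0+1$. Let $n\geq n_0$ and $m=n-1$, and take $N,R$ from Proposition \ref{prop:commutators}. Fix an even integer $a\geq9R+1$, and set $C_n=2Na+3$. After rescaling $\omega$ so that $\delta$ is slightly less than $1$, we may assume that
$$\delta<1\,,\qquad k/n!<\Vol(M)\,,\qquad c_G(M)>2Na+2\,.$$
Choose $\eta>0$ with $\delta<1-4\eta$. Put $k_0=2Na^n$ and $k_1=\max(k-k_0,0)$. We will embed $k_0+k_1$ closed balls of capacity $\delta$ into $M$. In this section $x$ denotes a point of $\R^{2m}=\C^m$.

For $s\in\{1,a\}$ let $T_s$ be a smooth radial function with compact support in $B^{2m}(s)$, nonincreasing in $|x|$, such that $0\leq T_s\leq s-\pi|x|^2$ on this ball and
$$T_s(x)=s-\eta-\pi|x|^2\quad\text{for }\pi|x|^2\leq s-2\eta\,.$$
Note that $\int T_1\leq1/n!$.

\tb{Step 1: a subgraph inside $M$.} For $0<c\leq1$, the convex body
$$X=\big\{\pi|x|^2\leq a\,,\ p\leq2c+2N(a-\pi|x|^2)\big\}$$
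lies in the closed ball of capacity $2Na+2$, so a neighborhood of it embeds into $M$. Its volume is $k_0/n!+2ca^m/m!$. Fix $c$ so small that there is $v$ with
$$k_1/n!<v<\Vol(M)-\Vol(X)\,.$$
Take $r$ so small that Lemma \ref{lem:spike} applies, $P(r)\subset B^{2m}(1)$, and $v-(2Na+2)r^m>k_1/n!$. There is then a smooth function $S\geq0$ of $|x_1|,\dots,|x_m|$, supported in $P(r)$ and nonincreasing along rays, with
$$\max S\leq v/r^m-2Na-2\qquad\text{and}\qquad\int S=k_1\int T_1\,.$$
Put $G=S+2NT_a$. The set
$$X_G=\big\{\pi|x|^2\leq a\,,\ p\leq2c+G(x)\big\}$$
is contained in $X\cup\big(P(r)\times\{p\leq v/r^m\}\big)$, and so it embeds into $M$. It remains to embed the balls into $X_G$.

\tb{Step 2: a factorization of $\phi_G$.} Let $L=4N+k_1+2$, and choose $0<\eps<c/(2L)$. The diffeomorphism $\phi_S^{-1}(\phi_{T_1})^{k_1}$ belongs to $\Ham(B^{2m}(1))$ and has zero Calabi invariant. By Proposition \ref{prop:commutators} it equals $\gamma\phi_K$, where $K\leq\eps$ and $\gamma$ is a product of $N$ commutators, all generated in $B^{2m}(R)$. With $\tau=\phi_{T_a/2}$, this gives
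$$\phi_G=\phi_S\,\tau^{4N}=(\phi_{T_1})^{k_1}\,\phi_K^{-1}\,\big(\gamma^{-1}\tau^{4N}\big)\,.$$

On $B^{2m}(9R)$ we have $\tau=-\id$, so $\tau^2$ commutes with $\Ham(B^{2m}(9R))$. An element of this group moves $B^{2m}(R)$ to a translate which is disjoint from its negative. Hence some conjugate $\tau'$ of $\tau$ by this group displaces $B^{2m}(R)$, and it satisfies $(\tau')^{-1}=\tau'\tau^{-2}$. By \eqref{eq:commutator} applied to $\tau'$, for $f,g\in\Ham(B^{2m}(R))$ the element $[f,g]\tau^4$ is a product of four conjugates of $\tau$. So $\gamma^{-1}\tau^{4N}$ is a product of $4N$ conjugates of $\tau$ by elements of $\Ham(B^{2m}(9R))$.

We have thus written $\phi_G=\phi_{h_{L-1}}\cdots\phi_{h_1}$, where the $h_i$ are supported in $B^{2m}(a)$ and are of three types. There are $4N$ of the form $\frac12T_a\circ g$ with $g\in\Ham(B^{2m}(9R))$, there are $k_1$ equal to $T_1$, and there is one, time-dependent, which is bounded below by $-\eps$. Take sector embeddings of the disk $\{p\leq a\}$ with $\sigma=\eta$, and with the corresponding $\beta$ put
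$$H=h_1*\dots*h_{L-1}*0\,.$$

\tb{Step 3: balls under the graph of $H$.} By \eqref{eq:sector}, the sets $\{p\leq h_i-\eta\}$, for the autonomous $h_i$, embed disjointly into
$$X_H=\big\{\pi|x|^2\leq a\,,\ p\leq c+H_\theta(x)\big\}\,.$$
For $h_i=T_1$ such a set contains the ball of capacity $1-3\eta>\delta$. For $h_i=\frac12T_a\circ g$ it contains a copy of the ellipsoid $\{\pi|x|^2+2p\leq a-4\eta\}$.

Recall that the $j$-th dilate of the standard $l$-simplex is a union of $j^l$ unimodular lattice simplices with disjoint interiors. The moment polytope of $\{\pi|x|^2+2p\leq2\}$ is a cone of height one over the second dilate of the standard $m$-simplex, so it splits into $2^m$ unimodular simplices. Dilating by $a/2$, we split the moment polytope of $\{\pi|x|^2+2p\leq a\}$ into $2^m(a/2)^n=a^n/2$ unimodular simplices. By Traynor's construction \cite{Traynor}, the preimage of the interior of each of them contains a ball of any capacity less than $1$. Since $\delta<1-4\eta/a$, each of our $4N$ ellipsoids contains $a^n/2$ disjoint closed balls of capacity $\delta$. Altogether $X_H$ contains $k_0+k_1$ such balls.

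\tb{Step 4: from $H$ to $G$.} We connect $H$ to $G$ by means of the Liouville flow of $\R^{2m}$, which preserves lower bounds on Hamiltonians. For $0<\lambda\leq1$ and a Hamiltonian $F$, put $F^{(\lambda)}(x)=\lambda^2F(x/\lambda)$. Its flow is the conjugate of the flow of $F$ by $x\mapsto\lambda x$. The function $G$ is nonnegative, nonincreasing along rays, and depends only on $|x_1|,\dots,|x_m|$. Therefore $G-G^{(\lambda)}$ is nonnegative and commutes with $G^{(\lambda)}$. Consider
$$H^\lambda=h_1^{(\lambda)}*\dots*h_{L-1}^{(\lambda)}*\big(G-G^{(\lambda)}\big)\,.$$
We have $H^1=H$, and the time-one map of $H^\lambda$ is $\phi_{G-G^{(\lambda)}}\phi_{G^{(\lambda)}}=\phi_G$. Moreover, $H^\lambda$ is supported in $B^{2m}(a)$, and $H^\lambda\geq-2L\eps>-c$.

For sufficiently small $\lambda_0$ we have $H^{\lambda_0}\leq c+G'$, where $G'=0*\dots*0*G$. Linear interpolation joins $G'$ to $G$ through nonnegative Hamiltonians with the same time-one map. Apply Lemma \ref{lem:graphs} to these two homotopies, with a cutoff $V$ whose level set $\{V=1\}$ is the closed ball $\{\pi|x|^2\leq a\}$. Over this ball we obtain
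$$X_H=\{p\leq c+H\}\cong\{p\leq c+H^{\lambda_0}\}\subset\{p\leq2c+G'\}\cong\{p\leq2c+G\}=X_G\,.$$
Together with Steps 1 and 3, this embeds $k_0+k_1\geq k$ disjoint closed balls of capacity $\delta$ into $M$.

Finally, suppose that $M$ has finite volume and $k\geq C_n^n\,n!\Vol(M)/c_G(M)^n$. Then every $\delta$ with $k\delta^n/n!<\Vol(M)$ satisfies $C_n\delta\leq c_G(M)$, and therefore $p_k(M)=1$. \qed

\end{document}
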